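\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\bMM}{\overline{\mathcal{M}}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
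\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\QM}{QM}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\AJ}{AJ}
\newcommand{\RHom}{\mathrm{RHom}_\pi}

\begin{document}

\title{Tautological classes that vanish on curves of compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Faber and Pandharipande conjectured that a tautological Chow class on $\bMM_{g,n}$ that vanishes on the locus of curves of compact type is the push-forward of a tautological class on the complement. We give a counterexample of codimension $12$ on $\bMM_{3,18}$, and deduce that the conjecture fails whenever $g \geq 3$ and $n \geq 18$, and for all $n$ when $g \geq 228$. The vanishing on compact type is proved by localization on Quot schemes of abelian surfaces. The obstruction on the boundary is a cusp form of weight $24$, obtained from the Gromov--Witten theory of an elliptic curve.
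\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The moduli space $\MM_{g,n}^\ct$ of curves of compact type is the complement of the image of the gluing map $\xi \colon \bMM_{g-1,n+2} \to \bMM_{g,n}$. By excision, a rational Chow class that vanishes on $\MM_{g,n}^\ct$ is a push-forward along $\xi$. Faber and Pandharipande conjectured that the same is true within the tautological rings, i.e., that
\begin{equation}\label{eq:FP}
R^{\bullet-1}(\bMM_{g-1,n+2}) \xrightarrow{\ \xi_*\ } R^\bullet(\bMM_{g,n}) \longrightarrow R^\bullet(\MM_{g,n}^\ct) \longrightarrow 0
\end{equation}
is exact; this is the compact type version of \cite[Conjecture~2]{FP}, stated in \cite[\S0.3]{FP}. In this paper, we use cycles supported on products of three elliptic curves to disprove it.

Write $I_{g,n} \subset R^\bullet(\bMM_{g,n})$ for the image of the first map in \eqref{eq:FP}.

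\begin{thm}\label{thm:main}
There is a class $\alpha \in R^{12}(\bMM_{3,18})$ that restricts to zero in $\CH^{12}(\MM_{3,18}^\ct)$ and is not homologous to any element of $I_{3,18}$.
\end{thm}

\noindent Thus \eqref{eq:FP} fails to be exact, and so does its analogue in cohomology.

The class $\alpha$ is supported on curves with three elliptic tails, and comes from the moduli stack $\cA_3$ of principally polarized abelian threefolds. Let $\cX \to \cA_3$ be the universal family. Over $\cA_1^3$, the polarization is a sum $\eps_1+\eps_2+\eps_3$ of three divisor classes. A homogeneous polynomial $F(\eps_1,\eps_2,\eps_3)$ of degree $a$ determines a class on the $a$th fiber power of $\cX$ over $\cA_1^3$. We project this to the summand of highest weight $(a,a,0)$ and push forward, to get
\[
T_{111}(F) \in \CH^{a+3}(\cX^a).
\]
See Section~\ref{sec:cycles} for the precise definition. On $\MM^\ct_{3,18}$, the class $2\alpha$ is the pullback of $T_{111}(\eps_1^9)$ along an Abel--Jacobi map, so the first half of Theorem~\ref{thm:main} is a consequence of the following.

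\begin{thm}\label{thm:A3}
If $F$ is homogeneous of degree $9$, then $T_{111}(F) = 0$ in $\CH^{12}(\cX^9)$.
\end{thm}

\noindent We deduce this from Chow relations among Humbert surfaces with coefficients, on the moduli spaces of $(1,1)$- and $(1,2)$-polarized abelian surfaces. Each such relation gives one on $\cA_3$, after adding an elliptic curve. The symmetry among three elliptic factors then allows us to eliminate every cycle except $\cA_1^3$.

For the second half of Theorem~\ref{thm:main}, we pair with Gromov--Witten classes of an elliptic curve. A tautological class in genus $g$ produces a linear combination of products of at most $g$ derivatives of the Eisenstein series $G_2$. For a class in $I_{g,n}$, at most $g-1$ factors are needed. The series attached to $\alpha$ has weight $24$, and we show that it needs three.

Gluing and forgetful maps carry the example to other moduli spaces.

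\begin{thm}\label{thm:all}
Suppose $g \geq 3$ and $n \geq 18$, or $g \geq 228$ and $n \geq 0$. Then neither \eqref{eq:FP} nor its analogue in cohomology is exact.
\end{thm}

Recall that $R^\bullet(\bMM_{g,n})$ is spanned by the classes of stable graphs decorated with $\kappa$- and $\psi$-classes, and that $I_{g,n}$ is spanned by those whose graph is not a tree \cite[Appendix~A]{GP03}. A relation among these generators restricts to compact type by discarding the graphs that are not trees. Theorem~\ref{thm:main} and excision therefore give:

\begin{cor}\label{cor:relations}
Some tautological relation in $\CH^{12}(\MM^\ct_{3,18})$ is not the restriction of any tautological relation that holds in $H^{24}(\bMM_{3,18})$. Furthermore, there is a class in $\CH^{11}(\bMM_{2,20})$ that is not tautological in cohomology, but whose push-forward to $\CH^{12}(\bMM_{3,18})$ is tautological and nonzero.
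\end{cor}

\begin{rem}\label{rem:sharp}
In cohomology, the genus $3$ and the $18$ markings are the least possible, in the following sense. The kernel of $H^{2k}(\bMM_{g,n}) \to H^{2k}(\MM_{g,n}^\ct)$ is $\xi_*H^{2k-2}(\bMM_{g-1,n+2})$, by \cite[8.2.8]{Deligne}. The even cohomology of $\bMM_{h,m}$ is tautological for $h \leq 1$, and for $h = 2$ and $m<20$ \cite{Keel, Petersen14, Petersen16}. So the cohomological analogue of \eqref{eq:FP} is exact for $g \leq 2$, and for $g = 3$ it is exact if and only if $n \leq 17$.
\end{rem}

\begin{rem}
Let us place these results among earlier work. Faber and Pandharipande also conjectured exactness of the corresponding sequences for smooth curves and for curves with rational tails. Our example says nothing about those two cases, which remain open.

Pixton's relations \cite{Pixton} hold on $\bMM_{g,n}$ \cite{Janda, PPZ}, so \eqref{eq:FP} is exact whenever they are complete on $\MM_{g,n}^\ct$. Canning, Larson, and Schmitt prove this completeness in several cases \cite{CLS}. By Corollary~\ref{cor:relations}, neither Pixton's relations nor any enlargement of them that is valid on $\bMM_{3,18}$ can be complete on $\MM_{3,18}^\ct$. Relations on $\bMM_{g,n}$ outside Pixton's span have recently been found in cohomology for $(g,n) = (2,14)$ \cite{CKPPPS}. In Chow, one has been obtained for $(4,27)$ assuming the Bloch--Beilinson conjecture \cite{Kong}, and one is announced for $g = 10^{60}$ \cite{OpenAI}. These hold on all of $\bMM_{g,n}$, so they are compatible with the exactness of \eqref{eq:FP}. The first non-tautological cycle on $\bMM_{2,20}$ is due to Graber and Pandharipande \cite{GP03}.

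The idea of producing relations among Noether--Lefschetz cycles by localization on a relative Quot scheme is due to Marian, Oprea, and Pandharipande, for K3 surfaces \cite{MOP}; their method also underlies \cite{OpenAI}. In cohomology, the relations that we need among Humbert surfaces are instances of the modularity theorem of Funke and Millson \cite{FM}, and the point of Section~\ref{sec:humbert} is that they hold in Chow. For recent work on related modularity questions, see \cite{Du, GGI}. Cycles on products of three modular curves in $\cA_3$, with coefficients, were considered by Gross and Savin \cite{GS}, and Torelli pullbacks of product loci are studied in \cite{COP}.
\end{rem}

\section{Preliminaries}

\subsection{Notation and conventions}
Varieties and stacks are over $\mathbb{C}$, and Chow and cohomology groups have coefficients in $\Q$. Pullback to a finite \'etale cover is then injective, so we may add level structures when proving an identity. Likewise, an isogeny of abelian schemes identifies their Chow rings.

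For an abelian scheme $\pi \colon A \to S$, we write $A^n$ for the $n$th fiber power, $A_s$ for a fiber, and $\lambda_i$ for the Chern classes of the Hodge bundle. A line bundle on $A$ is \emph{normalized} if it is symmetric and trivial along the zero section. Polarizations and other N\'eron--Severi classes are always lifted to $\CH^1(A)$ using normalized line bundles. We abbreviate $R\pi_* R\mathcal{H}om$ to $\RHom$.

\subsection{Divisor classes on abelian schemes}
Every abelian scheme $A \to S$ that we consider has a smooth base. Over each component of $S$, it is isogenous to a product $\prod A_i^{n_i}$, where the $(A_i,\theta_i)$ are polarized abelian schemes whose joint monodromy is Zariski dense in $G = \prod \Sp_{2g_i}$. Assume $S$ is connected, and let $\Lef(A) \subset \CH^\bullet(A)$ be the subalgebra generated by first Chern classes of normalized line bundles. The following is a special case of results in \cite{Ancona, OSullivan}.

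\begin{lemma}\label{lem:lef}
Restriction to a fiber is an isomorphism $\Lef(A) \cong H^\bullet(A_s)^G$. These algebras contain the classes of diagonals, and are preserved by pullback along homomorphisms and by push-forward along projections $A \times_S A' \to A$.
\end{lemma}

\begin{proof}
We recall the argument. The algebra $\Lef(\prod A_i^{n_i})$ is generated by the pullbacks of the $\theta_i$ along homomorphisms $A_i^{n_i} \to A_i$. By the decomposition of Deninger and Murre \cite{DM}, the class $\theta_i^{g_i}$ is a nonzero multiple of the zero section, and $\theta_i^{g_i+1} = 0$. The same generators, subject to the pullbacks of the relations $\theta_i^{g_i+1} = 0$, give a presentation of $H^\bullet(A_s)^G$ \cite{Thompson}. This proves all but the last assertion.

It follows that a class in $\Lef(A \times_S A')$ is a sum of eigenvectors for pullback by multiplication by $N$ on $A'$. Those of weight less than $2 \dim A'_s$ push forward to zero. The remaining one is the product of a class in $\Lef(A)$ with the zero section of $A'$.
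\end{proof}

\noindent In particular, a $G$-equivariant linear map $H^\bullet(A_s) \to H^\bullet(A'_s)$ lifts uniquely to a relative correspondence in $\Lef(A \times_S A')$. These lifts respect composition and base change, and their action is $\CH^\bullet(S)$-linear and commutes with proper push-forward on the base.

\subsection{Product cycles with coefficients}\label{sec:cycles}
Let $(A,\theta)$ be polarized, of relative dimension $g \in \{2,3\}$. The irreducible representation $V_a$ of $\Sp_{2g}$ with highest weight $(a,a,0,\ldots)$ occurs exactly once in $H^2(A_s)^{\otimes a}$. It is spanned by the tensors $x^{\otimes a}$, for $x \in \bigwedge^2 H^1(A_s)$ decomposable and primitive. Let $\Pi_a$ be the equivariant projector from $H^\bullet(A_s^a)$ onto $V_a$ that kills all K\"unneth components other than $H^2(A_s)^{\otimes a}$. We use the same symbol for its lift to a correspondence. Note that:
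\begin{itemize}
\item[$(*)$] For $v \in H^2(A_s)^{\otimes a}$, the projection $\Pi_a v$ is determined by the values $v(z^{\otimes a})$, where $z \in \bigwedge^2 H_1(A_s)$ is decomposable and $\theta(z) = 0$.
\end{itemize}

A \emph{splitting} of $(A,\theta)$ of degrees $(d_1,\ldots,d_g)$ is an ordered tuple of elliptic subgroups $E_i$ such that $\prod E_i \to A$ is an isogeny, and $\theta$ pulls back to the product polarization with degree $d_i$ on $E_i$. We then write $\theta = \eps_1 + \cdots + \eps_g$, where $\eps_i$ is the summand from $E_i$. Let $\cZ$ be the stack of abelian varieties with a polarization of given type and a splitting of given degrees. It is finite \'etale over $\cA_1^g$, and finite and unramified over the moduli stack of polarized abelian varieties.

A homogeneous polynomial $F(\eps_1,\ldots,\eps_g)$ of degree $a$ may be viewed as a symmetric tensor, and hence as a class in $\Lef^a(A^a)$ over $\cZ$. By $(*)$, the class $\Pi_a F$ depends only on $F$ modulo $\eps_1 + \cdots + \eps_g$.

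\begin{defi}
For principally polarized threefolds, let $T_{d_1d_2d_3}(F) \in \CH^{a+3}(\cX^a)$ be the push-forward of $\Pi_a F$ from the stack of splittings of degrees $(d_1,d_2,d_3)$.

For $m \in \{1,2\}$, let $\cB \to \cA_{1,m}$ be the universal $(1,m)$-polarized abelian surface. For even $b \geq 0$, the \emph{Humbert cycle} $H^m_{d_1d_2}(b) \in \CH^{b+1}(\cB^b)$ is the push-forward of $\Pi_b (\eps_1^b)$ from the stack of splittings of degrees $(d_1,d_2)$.
\end{defi}

\noindent Permuting the $d_i$ and the $\eps_i$ simultaneously does not change $T_{d_1d_2d_3}(F)$. Also, $H^m_{d_1d_2}(b) = H^m_{d_2d_1}(b)$, since $b$ is even.

\subsection{Push-forwards from Hilbert schemes}
Let $\pi \colon B \to S$ be a family of abelian surfaces as above, with relative Hilbert schemes of points $B^{[n]}$. Set
\[
X = P \times_S B^{[n_1]} \times_S B^{[n_2]},
\]
where $P$ is either $S$ or the dual abelian scheme. On $X \times_S B$, let $K_i$ be the tensor product of the $i$th universal ideal sheaf with a normalized line bundle on $P \times_S B$. Say that a class on $X \times_S B^b$ is \emph{standard} if it is a polynomial in:
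\begin{itemize}
\item the classes $\lambda_1$ and $\lambda_2$;
\item Chern classes of the $K_i$, pulled back along the $b$ projections to $X \times_S B$;
\item Chern classes of $\RHom(K,K')$, where $K$ and $K'$ are among $\cO$, $K_i$, and $\det K_i$.
\end{itemize}

\begin{lemma}\label{lem:EGL}
The push-forward of a standard class to $B^b$ lies in the subalgebra $\Lef(B^b)[\lambda_1,\lambda_2]$.
\end{lemma}

\begin{proof}
This is the recursion of Ellingsrud, G\"ottsche, and Lehn \cite[\S\S1--3]{EGL}, carried out over $S$. By Grothendieck--Riemann--Roch, the factors of the third kind can be replaced by push-forwards from further copies of $B$. By Lemma~\ref{lem:lef}, it then suffices to push forward a polynomial in Chern classes of pullbacks of the universal ideal sheaf $\cI_n$, with coefficients in $\Lef(B^N)[\lambda_1,\lambda_2]$, along $B^{[n]} \times_S B^N \to B^N$.

The nested Hilbert scheme $B^{[n-1,n]}$ is generically finite of degree $n$ over $B^{[n]}$, and it is the projectivization of $\cI_{n-1}$ over $B^{[n-1]} \times_S B$. On $B^{[n-1,n]} \times_S B$, we have $[\cI_n] = [\cI_{n-1}] - [\cO(1) \otimes \cO_\Delta]$. Moreover, powers of $c_1(\cO(1))$ push forward to polynomials in the Chern classes of $\cI_{n-1}$. Since $\ch(\cO_\Delta)$ lies in $\Lef(B^2)[\lambda_1,\lambda_2]$, this replaces $(n,N)$ by $(n-1,N+1)$, and the lemma follows by induction on $n$.
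\end{proof}

\section{Relations among Humbert cycles}\label{sec:humbert}

The goal of this section is to prove the following relations.

\begin{prop}\label{prop:humbert}
In the Chow groups of the fiber powers of $\cB$, we have
\begin{enumerate}
\item $H^1_{11}(2) = 0$;
\item $H^1_{22}(b) = c_b \, H^1_{11}(b)$ for $b \in \{0,2,4,6,8\}$;
\item $H^2_{22}(b) = c'_b \, H^2_{12}(b)$ for $b \in \{0,2,4\}$,
\end{enumerate}
where
\[
(c_0,c_2,c_4,c_6,c_8) = \big(6,\ 0,\ -\tfrac92,\ \tfrac38,\ -\tfrac{39}{32}\big) \quad \mbox{ and } \quad (c_0',c_2',c_4') = \big(9,\ -6,\ -\tfrac32\big).
\]
\end{prop}

\noindent Localization will show that these cycles are proportional. The constants can then be read off in cohomology.

\subsection{A Quot scheme with fixed determinant}
Fix one of the four rows of the following table, in which $c = kd$ and $r = k^2m - c$.
\begin{equation}\label{eq:table}
\begin{array}{ccc|ccc}
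m & k & d & c & r & 2c-r \\ \hline
1 & 2 & 1 & 2 & 2 & 2 \\
2 & 1 & 1 & 1 & 1 & 1 \\
1 & 3 & 2 & 6 & 3 & 9 \\
2 & 2 & 2 & 4 & 4 & 4
\end{array}
\end{equation}
Let $S$ be a connected quasi-projective finite \'etale cover of $\cA_{1,m}$ over which the polarization of the universal surface $\pi \colon B \to S$ is given by a normalized line bundle $L$. So $L^2 = 2m$ on fibers. Let $\Quot \to S$ be the projective scheme parametrizing exact sequences
\[
0 \to K \to \cO_{B_s}^{\oplus 2} \to Q \to 0
\]
in which $K$ has rank $2$, determinant $L^{-k}$, and second Chern class of degree $c$. The torus $\mathbb{G}_m$ acts on $\Quot$ by scaling the first summand of $\cO^{\oplus 2}$. Let $t$ be the equivariant first Chern class of this summand.

\begin{lemma}
There is an equivariant perfect obstruction theory on $\Quot$ whose virtual tangent bundle relative to $S$ has class
\begin{equation}\label{eq:Tvir}
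\RHom(K,Q) + R\pi_*\cO - \cO.
\end{equation}
This class has rank $2c-1$.
\end{lemma}

\begin{proof}
Without the condition on the determinant, this is the obstruction theory of \cite{OP}. It comes from the derived Quot scheme, whose relative tangent complex is $\RHom(K,Q)$ \cite{CFK}. Following \cite{STV}, we map the derived Quot scheme by $\det K$ to the derived Picard scheme of line bundles trivialized along the zero section. The tangent complex of the latter has cohomology $H^1(\cO)$ in degree $0$ and $H^2(\cO)$ in degree $1$, and the derivative of the map is the connecting homomorphism followed by the trace.

The derived fiber over the section $L^{-k}$ has truncation $\Quot$ and relative tangent complex of class \eqref{eq:Tvir}. It is quasi-smooth provided that $\Ext^2(K,Q) = 0$ and $\Ext^1(K,Q) \to H^2(\cO)$ is onto. Now $Q$ is a nonzero torsion sheaf, so $\Ext^2(K,Q) = \Hom(Q,K)^\vee$ vanishes. The Serre dual of the second map sends $1 \in H^0(\cO)$ to the class in $\Ext^1(Q,K)$ of the given extension, which is not split because $\cO^{\oplus 2}$ is torsion free. The rank is given by Riemann--Roch.
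\end{proof}

Let $b$ be even, with $0 \leq b \leq 2c-r$. On $\Quot \times_S B^b$, multiply the virtual class by the $b$ pullbacks of $\ch_2(K)$, push forward to $B^b$, and apply $\Pi_b$. The result is a polynomial in $t$, of total degree $2b-2c+1$. Since $b < 2c$, its coefficient of $t^{b-2c}$ is zero. On the other hand, virtual localization \cite{GP99} writes this coefficient as a sum over the fixed loci. We refer to the summands as \emph{contributions}, so that
\begin{equation}\label{eq:sumzero}
\mbox{the contributions of the fixed loci sum to zero in } \CH^{b+1}(B^b).
\end{equation}

\subsection{The fixed loci}
At a fixed point, $K = K_1 \oplus K_2$ is a sum of two ideal sheaves. Each is uniquely of the form $K_i = \cI_{Z_i}(-D_i)$, with $D_i$ an effective divisor and $Z_i$ finite, and this factorization is valid in flat families \cite{Fogarty}. Let $\beta_i$ be the class of $D_i$ and $n_i$ the length of $Z_i$. Then
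\begin{equation}\label{eq:numerics}
\beta_1 + \beta_2 = kL \quad \mbox{ and } \quad \beta_1 \cdot \beta_2 + n_1 + n_2 = c.
\end{equation}
Let $S'$ be the connected component of the relative N\'eron--Severi scheme that contains $\beta_1$. If $\beta_1 \in \Q L$, then $S' = S$. Otherwise, $S'$ is a Humbert surface: it is smooth, and finite and unramified over $S$, with normal bundle $R^2\pi_*\cO$. Let $Y$ be the open and closed part of the fixed locus determined by $(S',n_1,n_2)$.

\begin{lemma}\label{lem:contributions}
If $\beta_1 \in \Q L$, then the contribution of $Y$ is zero for $b>0$, and is a multiple of $\lambda_1$ for $b = 0$. If $\beta_1 \notin \Q L$ and $B$ has a splitting over $S'$, then the contribution of $Y$ is a rational multiple of the push-forward from $S'$ of $\Pi_b(\eps_1^b)$.
\end{lemma}

\begin{proof}
We claim that, before applying $\Pi_b$, the contribution is the push-forward of a class in $\Lef(B_{S'}^b)[\lambda_1,\lambda_2]$. The lemma follows from the claim. Indeed, $\Pi_b$ kills $\Lef^j$ for $j \neq b$, and it maps $\Lef^b$ onto $V_b^G$. If $S' = S$, then the class has codimension $b+1$, and $V_b^G = 0$ for $b>0$. Otherwise, it has codimension $b$, and $G = \SL_2 \times \SL_2$. The representation $V_b$ of $\Sp_4$ is the space of harmonic polynomials of degree $b$ in five variables, and $G$ acts through $\mathrm{SO}_4$, so $V_b^G$ is spanned by $\Pi_b(\eps_1^b)$.

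To prove the claim, we use that the virtual class of a quasi-projective scheme depends only on the $K$-theory class of its virtual tangent bundle \cite{Siebert}. For $Y$, this is $T_S$ plus the fixed part of \eqref{eq:Tvir}, which is
\begin{equation}\label{eq:Tfix}
\sum_{i} \big( \RHom(K_i,\cO) - \RHom(K_i,K_i) \big) + R\pi_*\cO - \cO.
\end{equation}
Suppressing the torus weights, the virtual normal bundle is
\begin{equation}\label{eq:Nvir}
N^\vir = \sum_{i \neq j} \big( \RHom(K_i,\cO) - \RHom(K_i,K_j) \big).
\end{equation}
Recall also that the relative tangent bundle of $B^{[n_i]}$ has class $R\pi_*\cO - \RHom(K_i,K_i)$.

Suppose $\beta_1$ or $\beta_2$ is zero. Then $Y = B^{[n_1]} \times_S B^{[n_2]} \times_S \PP(\pi_*L^k)$ is smooth, and its virtual class is the top Chern class of the difference between $T_{Y/S}$ and \eqref{eq:Tfix}. After pushing forward along the projective bundle, the claim follows from Lemma~\ref{lem:EGL}.

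Now suppose both are nonzero. We describe $Y$ as a zero locus, in the manner of \cite{GT}. Let $P$ be the part of $\Pic_{B/S}$ over $S'$. It is a torsor for the dual abelian scheme, and has a normalized section after a finite \'etale base change. Let $X = P \times_S B^{[n_1]} \times_S B^{[n_2]}$, which is smooth. On $X \times_S B$, let $K_1'$ and $K_2'$ be the universal sheaves of the form $\cI_{Z_1} \otimes M^{-1}$ and $\cI_{Z_2} \otimes M \otimes L^{-k}$, where $M$ is the line bundle parametrized by $P$. Since $L \cdot \beta_i > 0$, the groups $\Ext^2(K_i',\cO) = H^0(K_i')^\vee$ vanish on all fibers. So $C_i = \RHom(K_i',\cO)$ is represented by a complex of vector bundles $C_i^0 \to C_i^1$.

A nonzero map $K_i' \to \cO$ on a fiber is injective. Hence $Y$ is the zero scheme of the natural section of $C_1^1(1) \oplus C_2^1(1)$ on $\PP(C_1^0) \times_X \PP(C_2^0)$, and $K_i = K_i'(-1)$. The virtual tangent bundle of this zero scheme is $T_X + \sum_i (C_i(1) - \cO)$. If $S'$ is a Humbert surface, this equals $T_S$ plus \eqref{eq:Tfix}. If $S' = S$, it exceeds that class by $R^2\pi_*\cO$, and we correct this by adding the zero section of that line bundle. Thus $[Y]^\vir$ pushes forward to the Euler class of $C_1^1(1) \oplus C_2^1(1)$, times $-\lambda_1$ in the second case. Multiplying this Euler class by powers of the two hyperplane classes and pushing forward to $X$ gives products of Chern classes of $-C_1$ and $-C_2$. By \eqref{eq:Nvir}, the contribution therefore comes from a standard class on $X \times_S B^b$, and Lemma~\ref{lem:EGL} proves the claim.
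\end{proof}

\subsection{The leading contribution}
Say that $Y$ is \emph{leading} if $\beta_1$ or $\beta_2$ is the class of the first curve in a splitting of degrees $(1,m)$, when $d = 1$, or of degrees $(2,2)$, when $d = 2$.

\begin{lemma}\label{lem:leading}
The rational multiple in Lemma~\ref{lem:contributions} is the same for all leading fixed loci, and it is not zero.
\end{lemma}

\begin{proof}
Exchanging the two summands of $\cO^{\oplus 2}$ amounts to replacing $t$ by $-t$, and $b-2c$ is even. So we may assume that $\beta_1 = e$ is the class of an elliptic subgroup $E$ of degree $d$. Write $\beta = kL$ and $\chi = \beta^2/2 = r+c$. Then $e \cdot \beta = c$, so $n_1 = n_2 = 0$. Also, $(\beta-e)^2 = 2r>0$, so $\beta - e$ is ample.

The divisors of class $e$ are the fibers of $B \to J := B/E$. Let $\Gamma \subset J \times_{S'} B$ be the universal one. Then $Y$ is the bundle of lines $\PP(W)$ over $J$, where $W = \pi_*(L^k(-\Gamma))$ has rank $r$. It is smooth of dimension $r+2$, which is its virtual dimension, so $[Y]^\vir = [Y]$. By Lemma~\ref{lem:lef}, we may compute in the cohomology of the fiber over a point $s \in S'$.

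Let $\eta$ be the class of a point of $J_s$, let $h$ be the hyperplane class of $\PP(W)$, and set $u = t+h$. We have $\Gamma^2 = 0$, and the K\"unneth components of $\Gamma$ of even degree are $\eta$ and $e$. By Grothendieck--Riemann--Roch, the push-forward of a line bundle of class $\beta - j\Gamma$ has rank $\chi - jc$ and first Chern class $-j\chi\eta$. In particular,
\[
\int_{Y_s} h^{r-1}\eta = 1 \quad \mbox{ and } \quad \int_{Y_s} h^r = \chi,
\]
and the push-forward of a line bundle of class $u + \beta - j\Gamma$ has equivariant Euler class
\begin{equation}\label{eq:euler}
u^{\chi - jc}\,(1 - j\chi\eta/u).
\end{equation}

The line bundles $K_1$ and $K_2$ have classes $t - \Gamma$ and $\Gamma - h - \beta$. The positive terms of \eqref{eq:Nvir} are therefore the push-forwards of line bundles of class $\Gamma - t$ and $u + \beta - \Gamma$, and the first of these has Chern character zero. The negative terms come from the classes $\pm(u + \beta - 2\Gamma)$, and are dual to each other. By \eqref{eq:euler},
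\[
\eu(N^\vir)^{-1} = (-1)^{r-c}\, u^{r-2c}\,(1 - 3\chi\eta/u).
\]
Next, the K\"unneth component of $\ch_2(K) = \frac12(t-\Gamma)^2 + \frac12(\Gamma-h-\beta)^2$ in $H^2(B_s)$ is congruent to $-ue$ modulo $\beta$. Put $N = b+r-2c$. Since $\Pi_b$ kills every tensor with a factor $\beta$, the localization term is $(-1)^{r-c}\,\Pi_b(e^b)$ times
\[
\int_{Y_s} \big(u^N - 3\chi\eta\, u^{N-1}\big) = \chi \left[ \binom{N}{r} - 3\binom{N-1}{r-1} \right] t^{b-2c} = \frac{\chi}{r}\binom{N-1}{r-1}(N-3r)\,t^{b-2c}.
\]
This is nonzero, because $N \leq 0$. Finally, $e$ is congruent modulo $L$ to $-\frac{d}{m}\eps_1$.
\end{proof}

\subsection{Determining the constants}

\begin{proof}[Proof of Proposition~\ref{prop:humbert}]
We first list the fixed loci. After exchanging indices, we may assume $\ell := L \cdot \beta_1$ is at most $km$. The integer $\beta_1^2$ is even and nonnegative, and $k\ell - \beta_1^2 \leq c$ by \eqref{eq:numerics}. If $\beta_1 \notin \Q L$, then $2m\beta_1^2 < \ell^2$, by the Hodge index theorem. In the four rows of \eqref{eq:table}, this leaves the following values of $(\ell,\beta_1^2)$:
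\[
(1,0); \qquad (1,0); \qquad (1,0),\ (2,0),\ (3,4); \qquad (1,0),\ (2,0),\ (3,2).
\]
A class of positive degree and square zero is a positive multiple of the class of a unique elliptic subgroup, which extends uniquely to a splitting. A subgroup of degree $1$ gives a splitting of degrees $(1,m)$. In the cases $(3,4)$ and $(3,2)$, the classes $\beta_1 - L$ and $L - \beta_1$, respectively, have degree $1$ and square zero. In the case $(2,0)$, either $\beta_1$ is twice a class of degree $1$, or it is the class of a subgroup of degree $2$ whose complement has degree $1$ or $2$.

Thus, when $d = 1$, every fixed locus with $\beta_1 \notin \Q L$ is leading. When $d = 2$, every such fixed locus is either leading or carries a splitting of degrees $(1,m)$ over $S'$. The stack of splittings of degrees $(1,m)$ is $\cA_1 \times \cA_1$, which is irreducible. Now push \eqref{eq:sumzero} forward from $S$ to $\cA_{1,m}$ and apply Lemmas~\ref{lem:contributions} and~\ref{lem:leading}. The first two rows of \eqref{eq:table} prove (1), and show that $H^m_{1m}(0)$ is a multiple of $\lambda_1$. The last two rows show that, for $b$ as in (2) and (3),
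\begin{equation}\label{eq:proportional}
H^m_{22}(b) \in \Q\, H^m_{1m}(b) \ \mbox{ if } b>0, \qquad \mbox{ and } \qquad H^m_{22}(0) \in \Q\lambda_1.
\end{equation}

We now prove (2). The case $b = 2$ follows from (1). For $b \in \{0,4,6,8\}$, we use two facts about cycle classes in $H^2(\cA_2,V_b)$. The first, due to Petersen \cite{Petersen16}, is that the Gysin map from $H^0(\mathrm{Sym}^2\cA_1,V_b)$ is nonzero for even $b \neq 2$. In other words, $H^1_{11}(b)$ is not homologous to zero. So $H^1_{22}(b)$ is a multiple of $H^1_{11}(b)$, by \eqref{eq:proportional}, and the multiple can be computed in cohomology.

For the second fact, let $z(D)$ be the class of the locus of pairs $(B,\beta)$ with $\beta \in \mathrm{NS}(B)/\Z L$ and $(L \cdot \beta)^2 - 2\beta^2 = D$, with coefficient $\Pi_b(\beta^b)$. Then the $z(D)$, for $D>0$, are the Fourier coefficients of a modular form of weight $b + \frac52$ in Kohnen's plus space, which is cuspidal for $b>0$. This is the theorem of Funke and Millson \cite{FM}, applied to the lattice $L^\perp$ of discriminant $2$; for $b = 0$, see \cite{vdG}. The Shimura lift of this form has weight $2b+4$ for $\SL_2(\Z)$, is cuspidal for $b>0$, and its coefficients of $q$ and $q^2$ are $z(1)$ and $z(4) + 2^{b+1}z(1)$ \cite{Kohnen}. Since
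\[
z(1) = H^1_{11}(b) \quad \mbox{ and } \quad z(4) = 2^b\big(H^1_{22}(b) + H^1_{11}(b)\big),
\]
we get $c_b = 2^{-b}a_2 - 3$, where $a_2$ is the ratio of the coefficients of $q^2$ and $q$ in the Eisenstein series of weight $4$, or in the unique cusp form of weight $12$, $16$, or $20$. These ratios are $9$, $-24$, $216$, and $456$, which proves (2).

It remains to prove (3). Consider the stack of degree $2$ isogenies $B \to B'$, where $B'$ is principally polarized and $B$ has the induced polarization $L$. It has finite \'etale projections $p$ to $\cA_{1,2}$ and $p'$ to $\cA_2$. A fiber of $p$ consists of the three subgroups of order $2$ in the kernel $K(L)$ of the polarization. A fiber of $p'$ consists of the fifteen line bundles of order $2$ on $B'$. Splittings of $B$ correspond to splittings of $B'$, with the same classes $\eps_i$. The degree of $E_i$ is twice that of its image $E_i'$ if $E_i$ contains the subgroup, or equivalently if the line bundle is nontrivial on $E_i'$. Otherwise, the degrees are equal. We count as follows.
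\begin{itemize}
\item If $B$ has degrees $(1,2)$, then $K(L) = E_2[2]$, and all three quotients have degrees $(1,1)$.
\item If $B$ has degrees $(2,2)$, then the quotient by $E_1 \cap E_2$ has degrees $(1,1)$, and the other two have degrees $(2,2)$.
\item If $B'$ has degrees $(1,1)$, then there are $3$, $3$, and $9$ covers of degrees $(1,2)$, $(2,1)$, and $(2,2)$, respectively.
\item If $B'$ has degrees $(2,2)$, then three of the line bundles are trivial on both $E_i'$, so there are three covers of degrees $(2,2)$.
\end{itemize}
Omitting $b$ from the notation, it follows that
\[
p_*p'^*H^1_{11} = 6H^2_{12} + H^2_{22}, \qquad p'_*p^*H^2_{12} = 3H^1_{11}, \qquad p'_*p^*H^2_{22} = 9H^1_{11} + 3H^1_{22}.
\]
For $b = 2$, the first identity and (1) give $c_2' = -6$. For $b \in \{0,4\}$, the second identity shows that $H^2_{12}(b) \neq 0$, so $H^2_{22}(b)$ is a multiple of it, by \eqref{eq:proportional}. Applying $p'_*p^*$ shows that the multiple is $3 + c_b$, as required.
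\end{proof}

\section{A vanishing result for abelian threefolds}

\subsection{Adding an elliptic curve}
For even $b$, let $p_b(y)$ be the Gegenbauer polynomial $C_b^{3/2}(s)$, written in terms of $y = (1-s^2)/4$ and scaled so that $p_b(0) = 1$. Explicitly,
\begin{align*}
p_0 &= 1, & p_6 &= 1 - 27y + 198y^2 - 429y^3, \\
p_2 &= 1 - 5y, & p_8 &= 1 - 44y + 572y^2 - 2860y^3 + 4862y^4. \\
p_4 &= 1 - 14y + 42y^2,
\end{align*}
For the rest of this section, set $y = \eps_2\eps_3/\eps_1^2$ and $P_b = \eps_1^9\,p_b(y)$. For $b \leq 8$, this is a polynomial of degree $9$.

\begin{lemma}\label{lem:transfer}
In $\CH^{12}(\cX^9)$, we have
\begin{enumerate}
\item $T_{111}(P_2) = 0$;
\item $T_{122}(P_b) = c_b\,T_{111}(P_b)$ for $b \in \{0,2,4,6,8\}$;
\item $T_{222}(P_b) = c_b'\,T_{212}(P_b)$ for $b \in \{0,2,4\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{N}_m$ be the stack of principally polarized threefolds $A$ with an elliptic subgroup $E_1$ of degree $m$. The complementary surface $B \subset A$ has a polarization $L$ of type $(1,m)$, and $\theta$ pulls back to $\eps_1 + L$ on $E_1 \times B$. The stack $\mathcal{N}_m$ is finite over $\cA_3$ and finite \'etale over $\cA_1 \times \cA_{1,m}$. Splittings of $B$ of degrees $(d_2,d_3)$ are the same as splittings of $A$ of degrees $(m,d_2,d_3)$ that begin with $E_1$.

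The linear map
\[
j \colon H^\bullet(B_s^b) \to H^\bullet(A_s^9), \qquad j(v) = \Pi_9\big(\Pi_b(v) \otimes \eps_1^{\otimes (9-b)}\big),
\]
is equivariant for $\SL_2 \times \Sp_4$, so it lifts to a correspondence over $\mathcal{N}_m$. We claim that, given a splitting $L = \eps_2 + \eps_3$, we have $j(\eps_2^b) = \kappa_b\,\Pi_9(P_b)$, for a nonzero constant $\kappa_b$ that depends only on $b$. Granting this, pull $H^m_{d_2d_3}(b)$ back to $\mathcal{N}_m$, apply $j$, and push forward to $\cX^9$. The result is $\kappa_b\,T_{md_2d_3}(P_b)$, so the lemma follows from Proposition~\ref{prop:humbert}.

By Lemma~\ref{lem:lef} and $(*)$, the claim can be tested on decomposable $z \in \bigwedge^2 H_1(A_s)$ with $\theta(z) = 0$. Let $x_i = \eps_i(z)$, and let $z_B$ be the component of $z$ in $\bigwedge^2 H_1(B_s)$. The primitive part of $\bigwedge^2 H_1(B_s)$ has dimension $5$. Scale its invariant quadratic form $\nu$ so that the linear form $\eps_2 - \eps_3$ has norm $1$. Then $\Pi_b(\eps_2^b)$ is the harmonic projection of $2^{-b}(\eps_2-\eps_3)^b$, which is a nonzero multiple of
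\[
\nu^{b/2}\, C_b^{3/2}\big((\eps_2-\eps_3)/\sqrt{\nu}\big).
\]
Since $z_B$ is decomposable, the Pl\"ucker relation says that $\nu$ takes the value $(x_2+x_3)^2 = x_1^2$ on its primitive part. Finally, $(x_2-x_3)^2/x_1^2 = 1 - 4x_2x_3/x_1^2$, and the claim follows.
\end{proof}

\subsection{Eliminating the cycles of degree two}

\begin{proof}[Proof of Theorem~\ref{thm:A3}]
We work modulo $\eps_1+\eps_2+\eps_3$. Let $s_2$ and $s_3$ be the remaining elementary symmetric polynomials. The symmetric polynomials of degree $9$ are spanned by $v = s_3^3$ and $w = s_2^3s_3$. Since $T_{111}(F)$ depends only on the symmetrization of $F$, it is enough to show that $T_{111}(v)$ and $T_{111}(w)$ vanish.

The sum of $\eps_1^9y^j$ over cyclic permutations of the variables is $s_3^j\sum_i \eps_i^{9-3j}$. For $j = 0,\ldots,4$, Newton's identities evaluate this as
\[
3v - 9w, \qquad 3v - 2w, \qquad 3v, \qquad 3v, \qquad 3v + w.
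\]
Hence the cyclic sums of $P_0, P_2, \ldots, P_8$ are
\begin{equation}\label{eq:cyclic}
3v - 9w, \quad -12v + w, \quad 87v + 19w, \quad -771v + 45w, \quad 7593v + 4941w.
\end{equation}
Set $\tau = \frac13 T_{111}(v)$. Lemma~\ref{lem:transfer}(1) says that $T_{111}(w) = 12\,T_{111}(v)$, so we must show $\tau = 0$. By \eqref{eq:cyclic}, the classes $T_{111}(P_b)$ are
\[
-105\,\tau, \qquad 0, \qquad 315\,\tau, \qquad -231\,\tau, \qquad 66885\,\tau.
\]
Multiplying by $c_b$ gives $T_{122}(P_b)$. Solving the resulting triangular system, we find that the classes $T_{122}(\eps_1^9y^j)$, for $j = 0,\ldots,4$, are
\begin{equation}\label{eq:moments}
-630\,\tau, \qquad -126\,\tau, \qquad -\tfrac{243}{4}\,\tau, \qquad -\tfrac{171}{8}\,\tau, \qquad -\tfrac{1485}{64}\,\tau.
\end{equation}

Now $T_{222}(F)$ also depends only on the symmetrization of $F$, and \eqref{eq:cyclic} shows that $3P_0 + 8P_2 + P_4$ symmetrizes to zero. By Lemma~\ref{lem:transfer}(3),
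\[
0 = T_{212}\big(27P_0 - 48P_2 - \tfrac32P_4\big) = -\tfrac92\,T_{212}\big(5\eps_1^9 - 58\eps_1^7\eps_2\eps_3 + 14\eps_1^5\eps_2^2\eps_3^2\big).
\]
Exchanging the first two elliptic curves, we see that $T_{122}$ kills $5\eps_2^9 - 58\eps_1\eps_2^7\eps_3 + 14\eps_1^2\eps_2^5\eps_3^2$. It therefore kills the sum of this polynomial and its image under $\eps_2 \leftrightarrow \eps_3$. Write $\eps_2 = -x\eps_1$ and $\eps_3 = -x'\eps_1$, so $x + x' = 1$ and $xx' = y$. The sum is then $-\eps_1^9$ times
\[
5(x^9+x'^9) + 58y(x^6+x'^6) + 14y^2(x^3+x'^3) = 5 + 13y - 199y^2 + 330y^3 - 71y^4.
\]
Substituting \eqref{eq:moments} gives
\[
0 = \Big(-3150 - 1638 + \frac{48357}{4} - \frac{28215}{4} + \frac{105435}{64}\Big)\,\tau = \frac{121275}{64}\,\tau.
\]
So $\tau = 0$, which proves the theorem.
\end{proof}

\begin{rem}
The same elimination in degree $6$ gives a check on the constants in Proposition~\ref{prop:humbert}. With $v = s_3^2$, the analogue of \eqref{eq:moments} is $(90, 18, -\frac{27}{4}, -\frac{45}{8})\,\tau$, and the final polynomial is $3 - 12y + 13y^2 - 6y^3$. The terms cancel exactly, and no new relation appears. This is in keeping with Remark~\ref{rem:sharp}, since degree $6$ corresponds to $12$ markings.
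\end{rem}

\section{A tautological class on $\bMM_{3,18}$}

\subsection{Construction of the class}
Label the markings $p_1, p_1', \ldots, p_9, p_9'$. The divisors $p_i - p_i'$, twisted to have degree zero on every component, define an Abel--Jacobi map
\[
\AJ \colon \MM^\ct_{3,18} \to \cX^9.
\]
Let $\sigma \colon \cA_1^3 \to \MM_3^\ct$ attach three elliptic curves to a rational curve. The fiber product $\cA_1^3 \times_{\MM_3^\ct} \MM^\ct_{3,18}$ has one component, of multiplicity one, for each ordered partition $U = (U_0,U_1,U_2,U_3)$ of the markings. This component is parametrized by the compact type locus $\MM_U^\ct$ in
\[
\bMM_U = \bMM_{0,|U_0|+3} \times \prod_{i=1}^3 \bMM_{1,|U_i|+1}.
\]
On $\MM_U^\ct$, the Jacobian has a splitting of degrees $(1,1,1)$, so we can pull back $\Pi_9(\eps_1^9)$ along $\AJ$. By Lemma~\ref{lem:lef}, the result is a polynomial in divisor classes from the three factors of genus $1$. Extend these divisor classes arbitrarily to the compactified factors, and let $\alpha_U \in \CH^9(\bMM_U)$ be the resulting polynomial.

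\begin{defi}
The class $\alpha \in \CH^{12}(\bMM_{3,18})$ is the sum of the push-forwards of the $\alpha_U$ along the gluing maps.
\end{defi}

\noindent It is tautological, because every divisor class on $\bMM_{1,n}$ is a combination of boundary divisors.

\begin{prop}\label{prop:vanish}
The restriction of $\alpha$ to $\MM^\ct_{3,18}$ is $\frac12\AJ^*T_{111}(\eps_1^9)$, and hence is zero.
\end{prop}

\begin{proof}
The map $i \colon \cA_1^3 \to \cA_3$ is unramified, between smooth stacks, so it has a refined Gysin homomorphism. Let $Z = \cA_1^3 \times_{\cA_3} \MM_3^\ct$, and view $\sigma$ as a section of $Z \to \cA_1^3$. We claim that
\begin{equation}\label{eq:torelli}
i^![\MM_3^\ct] = 2\,\sigma_*[\cA_1^3] \quad \mbox{ in } \CH_3(Z).
\end{equation}
A point of $Z$ is a curve of compact type with three ordered components of genus $1$. So $Z$ is covered by three finite maps from $\cA_1 \times \MM_{1,2}^\ct \times \cA_1$, one for each choice of middle component in a chain. The coarse space of $\cA_1$ is the affine line, and $\CH^1(\MM^\ct_{1,2})$ is spanned by the boundary divisor. Each of the three boundary divisors maps onto the image of $\sigma$, so $\CH_3(Z)$ is spanned by $\sigma_*[\cA_1^3]$. The Torelli map $\MM_3^\ct \to \cA_3$ is proper of degree $2$, so $i^![\MM_3^\ct]$ pushes forward to $2[\cA_1^3]$. This proves \eqref{eq:torelli}.

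By the compatibility of Gysin maps with push-forward and with each other, $\AJ^*T_{111}(\eps_1^9)$ is the push-forward of $\AJ^*\Pi_9(\eps_1^9) \cap i^![\MM^\ct_{3,18}]$. The class $i^![\MM^\ct_{3,18}]$ is the flat pullback of \eqref{eq:torelli}, which is the image of $2\sum_U[\MM_U^\ct]$. This gives the first assertion, and the second is Theorem~\ref{thm:A3}.
\end{proof}

\subsection{A filtration of quasimodular forms}
Let $\partial = q\frac{d}{dq}$, and set
\[
G_2 = -\frac{1}{24} + \sum_{d>0}\sigma_1(d)q^d \quad \mbox{ and } \quad G_4 = \frac{1}{240} + \sum_{d>0}\sigma_3(d)q^d.
\]
Together with the Eisenstein series $G_6$, these freely generate the graded ring $\QM \subset \Q[[q]]$ of quasimodular forms. The derivation $\partial$ raises weight by $2$, and $\partial\QM$ contains no nonzero modular form \cite[\S5.3]{Zagier}. Let $\cF_g \subset \QM$ be the span of all products of at most $g$ series of the form $\partial^iG_2$.

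Fix an elliptic curve $E$, with point class $\omega \in H^2(E)$. For $\zeta \in H^\bullet(\bMM_{g,n})$ and $\gamma \in H^\bullet(E^n)$, form the Gromov--Witten series
\[
\langle \zeta, \gamma \rangle = \sum_{d \geq 0} q^d \int_{[\bMM_{g,n}(E,d)]^\vir} \zeta \cdot \ev^*\gamma.
\]
The quasimodularity of such series goes back to \cite{OkP}. The reduction to genus at most $1$ in the next proof is the reconstruction argument of \cite{FP}, applied to $E$ in \cite{LSZ}; we keep track of the number of factors.

\begin{lemma}\label{lem:filtration}
If $\zeta \in R^\bullet(\bMM_{g,n})$, then $\langle \zeta,\gamma\rangle \in \cF_g$. If $\zeta \in I_{g,n}$, then $\langle \zeta,\gamma\rangle \in \cF_{g-1}$.
\end{lemma}

\begin{proof}
We use induction on $3g-3+n$. By the splitting axioms \cite{Behrend}, the series of a class in $I_{g,n}$ is a series in genus $g-1$, and so lies in $\cF_{g-1}$. Similarly, the push-forward of a tautological class from a separating divisor gives an element of $\cF_{g_1}\cF_{g_2} \subset \cF_g$. It remains to treat a monomial $\zeta$ in $\kappa$- and $\psi$-classes.

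If $g = 0$, then only $d = 0$ contributes, and the series is constant. For $g \geq 1$, every such monomial of degree at least $g$ is a sum of push-forwards of tautological classes from the boundary \cite[Proposition~2]{FP}. So we may assume $\deg\zeta < g$. The virtual dimension is $2g-2+n$, and $\gamma$ has complex degree at most $n$, so the series vanishes unless $\deg \zeta \geq 2g-2$. This leaves only $g = 1$, $\zeta = 1$, and $\gamma = \omega^{\otimes n}$, where the series is $\partial^{n-1}G_2$.
\end{proof}

\begin{lemma}\label{lem:RC}
The series $G_2^2\,\partial^9G_2$ is not contained in $\cF_2 + \partial\QM$.
\end{lemma}

\begin{proof}
Both subspaces are graded, so we work in weight $24$, modulo $\partial\QM$. By the Leibniz rule, the image of $\cF_2$ is spanned by $G_2\,\partial^{10}G_2$. Since $G_2^2 = \frac{5}{12}G_4 - \frac12\partial G_2$, it suffices to show that $G_2\,\partial^{10}G_2$ and $G_4\,\partial^9G_2$ are linearly independent modulo $\partial\QM$. Consider the corrected Rankin--Cohen brackets
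\begin{align*}
f_1 &= \sum_{j=0}^{10}(-1)^j\binom{11}{10-j}\binom{11}{j}\,\partial^jG_2\,\partial^{10-j}G_2 + \frac{1}{12}\,\partial^{11}G_2, \\
f_2 &= \sum_{j=0}^{9}(-1)^j\binom{12}{9-j}\binom{10}{j}\,\partial^jG_4\,\partial^{9-j}G_2 - \frac{1}{26}\,\partial^{10}G_4.
\end{align*}
They are congruent to $\binom{22}{10}G_2\,\partial^{10}G_2$ and $\binom{22}{9}G_4\,\partial^9G_2$, respectively.

Let $\delta$ be the partial derivative with respect to $G_2$ on $\Q[G_2,G_4,G_6]$. Then $\delta G_2 = 1$, $\delta G_4 = 0$, and $\delta\,\partial^jG_k = -2j(j+k-1)\,\partial^{j-1}G_k$ for $j \geq 1$. Under $\delta$, the two sums telescope to $22\,\partial^{10}G_2$ and $-10\,\partial^9G_4$, and these cancel against the correction terms. So $f_1$ and $f_2$ are modular forms. Their expansions begin
\[
f_1 = -\tfrac56\,q - 2766\,q^2 + \cdots \quad \mbox{ and } \quad f_2 = \tfrac{101}{78}\,q + \tfrac{44116}{13}\,q^2 + \cdots.
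\]
Hence they are linearly independent, and remain so modulo $\partial\QM$.
\end{proof}

\subsection{Pairing with Gromov--Witten classes}
Use coordinates $(x_1,x_1',\ldots,x_9,x_9')$ on $E^{18}$, matching the labels of the markings, and let
\[
\gamma = x_1^*\omega \cdot \prod_{i=1}^9 (x_i - x_i')^*\omega.
\]

\begin{prop}\label{prop:series}
The series $\langle\alpha,\gamma\rangle$ is quasimodular, and is congruent to $-2^9\,G_2^2\,\partial^9G_2$ modulo $\partial\QM$.
\end{prop}

\begin{proof}
Apply the splitting axiom to each $\alpha_U$. The genus $0$ vertex is contracted. Let $d_i$ be the degree on the $i$th vertex of genus $1$.

For $d_i>0$, the space $\bMM_{1,|U_i|+1}(E,d_i)$ is smooth of the expected dimension. It has one component for each of the $\sigma_1(d_i)$ isogenies $\phi_i \colon E_i \to E$ of degree $d_i$. This component is the product of $E$, which records the image of the node, with the fiber of $\bMM_{1,|U_i|+1} \to \bMM_{1,1}$ over $E_i$. For $d_i = 0$, the virtual class is $-\lambda_1 \cap [E \times \bMM_{1,|U_i|+1}]$. It is homologous to $-\frac{1}{24}$ times a cycle of the same form, with $E_i$ any smooth elliptic curve and $\phi_i = 0$. Accordingly, set $\sigma_1(0) = -\frac1{24}$.

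Fix $(\phi_1,\phi_2,\phi_3)$. Let $C = \sigma(E_1,E_2,E_3)$, with Jacobian $A = E_1 \times E_2 \times E_3$, and let $\phi \colon A \to E$ be the sum of the $\phi_i$. Matching the images of the nodes leaves a single factor $E$, which acts by translating the map. The class $x_1^*\omega$ integrates to $1$ along it, and the rest of the integrand is translation invariant. As $U$ varies, the cycles that remain are the components of the fiber of $\MM_{3,18}^\ct \to \MM_3^\ct$ over $C$. They map birationally to the components of $C^{18}$, and the integrand is pulled back from $A^9$ by $\AJ$. The difference map $C \times C \to A$ sends the fundamental class to $\sum_{i \neq j}[E_i \times E_j] = 2\theta$. So the term for $\phi$ is
\begin{equation}\label{eq:term}
2^9\int_{A^9}\Pi_9(\eps_1^9) \cdot (\theta\cdot\phi^*\omega)^{\otimes 9}.
\end{equation}

The expression \eqref{eq:term} makes sense for arbitrary linear maps $\phi_i^* \colon H^1(E) \to H^1(E_i)$. It is a homogeneous polynomial of degree $18$ in these maps, invariant under $\SL_2^3$. Hence it is a homogeneous polynomial $\Phi(d_1,d_2,d_3)$ of degree $9$ in their determinants.

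Suppose $d_1+d_2+d_3 = 0$. Then $x = \phi^*\omega$ is decomposable and primitive, so $x^{\otimes 9} \in V_9$. The projector $\Pi_9$ is self-adjoint for the ninth tensor power of the invariant pairing $\int_A \theta\,x\,x'$ on $H^2(A)$, so it can be dropped from \eqref{eq:term}. Since $\int_A\eps_1\theta x = d_2+d_3 = -d_1$, we conclude that
\[
\Phi \equiv -2^9d_1^9 \pmod{d_1+d_2+d_3}.
\]
Finally,
\[
\langle\alpha,\gamma\rangle = \sum_{d_1,d_2,d_3 \geq 0}\Phi(d_1,d_2,d_3)\,\sigma_1(d_1)\sigma_1(d_2)\sigma_1(d_3)\,q^{d_1+d_2+d_3}.
\]
In this sum, the monomial $d_1^9$ gives $G_2^2\,\partial^9G_2$, and any multiple of $d_1+d_2+d_3$ gives an element of $\partial\QM$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The class $\alpha$ is tautological, and it vanishes on compact type by Proposition~\ref{prop:vanish}. If it were homologous to an element of $I_{3,18}$, then $\langle\alpha,\gamma\rangle$ would lie in $\cF_2$, by Lemma~\ref{lem:filtration}. This contradicts Proposition~\ref{prop:series} and Lemma~\ref{lem:RC}.
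\end{proof}

\section{Other genera and numbers of markings}

Say that a tautological class is \emph{obstructed} if it vanishes in $\CH^\bullet(\MM_{g,n}^\ct)$ and is not homologous to an element of $I_{g,n}$. We use the following consequences of the intersection formulas in \cite[Appendix~A]{GP03}. The subspaces $I_{g,n}$ are ideals, and are preserved by push-forward along forgetful maps. If $j$ is the gluing map of a tree, then $j^*I_{g,n}$ lies in the span of the products of tautological classes in which at least one factor belongs to the corresponding ideal $I_{g',n'}$.

We also use that $\lambda_h\lambda_{h-1}$ annihilates $I_{h,n}$ and vanishes on the boundary of $\bMM_{h,1}$, and that
\begin{equation}\label{eq:faber}
\int_{\bMM_{h,2}}\lambda_h\lambda_{h-1}\psi_1^{h} = \int_{\bMM_{h,1}}\lambda_h\lambda_{h-1}\psi_1^{h-1} \neq 0
\end{equation}
for $h \geq 1$; see \cite{Faber}.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
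We must find an obstructed class in each case. If $\zeta$ is obstructed and $\pi \colon \bMM_{g,n+1} \to \bMM_{g,n}$ is the forgetful map, then $\pi^*\zeta$ is obstructed, because $\pi_*(\psi_{n+1}\pi^*\zeta) = (2g-2+n)\zeta$. By Theorem~\ref{thm:main}, it therefore suffices to treat $\bMM_{g,18}$ for $g \geq 4$, and $\bMM_g$ for $g \geq 228$.

In the first case, let $h = g-3$, and let $j \colon \bMM_{3,18} \times \bMM_{h,2} \to \bMM_{g,18}$ be the gluing map. The class $\zeta = j_*(\alpha \otimes 1)$ vanishes on compact type. The map $j$ is a closed embedding, so
\[
j^*\zeta = -\psi\alpha \otimes 1 - \alpha \otimes \psi,
\]
with $\psi$-classes taken at the node. Multiply by $1 \otimes \lambda_h\lambda_{h-1}\psi^{h-1}$ and push forward to $\bMM_{3,18}$. This operation takes $j^*I_{g,18}$ into $I_{3,18}$. By \eqref{eq:faber}, it takes $j^*\zeta$ to a nonzero multiple of $\alpha$. Hence $\zeta$ is obstructed.

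In the second case, write $g = 3 + h_1 + \cdots + h_{18}$ with the $h_i$ distinct and at least $4$. This is possible since $4 + 5 + \cdots + 21 = 225$. Let
\[
j \colon \bMM_{3,18} \times \prod_i\bMM_{h_i,1} \to \bMM_g
\]
be the gluing map, and again set $\zeta = j_*(\alpha \otimes 1)$. Multiply $j^*\zeta$ by $\lambda_{h_i}\lambda_{h_i-1}\psi^{h_i-2}$ on the $i$th tail, for every $i$.

The excess intersection formula writes $j^*\zeta$ as a sum over stable graphs with two contractions to the graph of $j$. A term survives the multiplication only if each of the $18$ tails of the first contraction is a single vertex of genus $h_i$. The rest of such a graph has genus $3$. So each tail of the second contraction contains at least one of these vertices, and hence exactly one. Comparing total genera and using stability, it consists of that vertex alone. Since the $h_i$ are distinct, the two contractions agree.

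Thus only the term $(\alpha \otimes 1)\prod_i(-\psi_i-\psi_i')$ survives, where $\psi_i$ and $\psi_i'$ are taken at the two branches of the $i$th node. Pushing forward to $\bMM_{3,18}$ gives a nonzero multiple of $\alpha$, by \eqref{eq:faber}. As before, the same operation takes $j^*I_{g,0}$ into $I_{3,18}$, so $\zeta$ is obstructed.
\end{proof}

\end{document}
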